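\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\usepackage{hyperref}

\newtheorem{tw}{Theorem}[section]
\newtheorem{lm}[tw]{Lemma}
\newtheorem{pr}[tw]{Proposition}
\theoremstyle{definition}
\newtheorem{df}{Definition}[section]
\newtheorem{uw}{Remark}[section]

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\vep}{\varepsilon}

\title{On non-obvious isomorphisms of interval exchange transformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Chaika asked whether almost every interval exchange transformation with a given permutation has only obvious isomorphic copies with the same permutation. We show that the answer is negative for every non-degenerate permutation with at least five singularities: almost every such transformation has continuum many isomorphic copies, no two of which are conjugate by a piecewise isometry. The same construction shows that in each stratum with at least three zeros the vertical flow of almost every translation surface is isomorphic to the vertical flows of continuum many surfaces of that stratum with pairwise non-homeomorphic vertical foliations.
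\end{abstract}

\footnotesize
\tableofcontents
\normalsize

\section{Introduction}
Let $T=T_{\pi,\lambda}$ be the exchange of $d$ intervals with permutation $\pi$ and length vector $\lambda$, regarded as an automorphism of an interval with Lebesgue measure. We are interested in how much of $\lambda$ can be recovered from the isomorphism class of $T$. For $d=2$ the answer comes from spectral theory: $T$ is a rotation, and the eigenvalues of an irrational rotation determine its angle up to sign. For permutations which are not rotations this invariant is useless, since $T$ is weakly mixing for almost every $\lambda$~\cite{AF}.

Some isomorphisms exist for geometric reasons. For instance, if $\pi$ reverses the order of the intervals, a reflection conjugates $T_{\pi,(\lambda_1,\dots,\lambda_d)}$ to $T_{\pi,(\lambda_d,\dots,\lambda_1)}$. We will call an isomorphism \emph{obvious} if on some subinterval it coincides almost everywhere with an isometry.\footnote{For minimal interval exchanges these are exactly the conjugacies by piecewise isometries with finitely many pieces, see the proof of Lemma~\ref{lm:obvious}.} Two results suggest that typical systems admit few isomorphisms:
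\begin{itemize}
\item[(A)] every ergodic automorphism is disjoint from almost every interval exchange, so each isomorphism class has measure zero (Chaika~\cite{Ch}),
\item[(B)] in each non-hyperelliptic component of a stratum, the vertical flow is disjoint from its inverse for a residual set of translation surfaces (Berk, Fr\k{a}czek and de la Rue~\cite{BFR}).
\end{itemize}
On the other hand, non-obvious isomorphisms are known for special parameters. For example, some exchanges of three intervals are isomorphic to rotations although they are topologically weakly mixing~\cite{FHZ}. At the end of~\cite{Ch} Chaika asked whether, for a given permutation $\pi$, almost every interval exchange has no isomorphic copies with permutation $\pi$ other than possibly obvious ones.

We answer this question in the negative (Theorem~\ref{tw:iet}). If $\pi$ is non-degenerate and has at least five singularities,\footnote{These notions are recalled in Section~\ref{se:sing}. Three singularities are enough when both ends of the interval belong to the same one, and there is an example with seven intervals.} then for almost every $\lambda$ there is a Cantor set of vectors $\lambda'$ such that $T_{\pi,\lambda'}$ is isomorphic to $T_{\pi,\lambda}$, and only countably many of these copies are obvious. The answer therefore stays negative under any other reading of the word ``obvious'' which allows countably many copies. There is a parallel statement for flows (Theorem~\ref{tw:flow}). In every stratum with at least three zeros, in particular in the principal stratum in each genus $g\geq 3$, the isomorphism class of a typical vertical flow does not determine the topological type of its foliation, even when all absolute periods are known.

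The mechanism is as follows. At some steps of the Rauzy induction the induced map is a product $R_0\sigma$, where $\sigma$ is an exchange supported on a short interval which lies deep inside an interval of continuity of $R_0$. Replacing $\sigma$ by $R_0\sigma R_0^{-1}$ changes the lengths, but it changes neither the permutation nor the conjugacy class. If the return times on the two sides of the support of $\sigma$ agree, this conjugacy extends to the original interval and moves only a set of small measure. Infinitely many such moves can be composed, and the limits are the required copies.

Several ingredients are classical. Geometrically, $\sigma$ is a surface attached along a short slit, as in~\cite{EMZ}, and a move is a deformation of relative periods which twists a pair of homologous cylinders; for such deformations see~\cite{Mc,HW}. Passing to a limit of explicit conjugacies goes back to Veech~\cite{V69} and to Anosov and Katok~\cite{AK}. The point of the present paper is that such a limit can be taken starting from almost every parameter and without leaving the given permutation.

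\section{Definitions}

\subsection{Interval exchanges}
Fix an alphabet $\cA$ with $d\geq 2$ letters. A \emph{permutation} $\pi$ is a pair of orderings of $\cA$, called the top row and the bottom row. All permutations are assumed to be \emph{irreducible}: there is no $0<k<d$ for which the first $k$ letters of the two rows form the same set. We write $\R_+=(0,\infty)$, $|\lambda|=\sum_\alpha|\lambda_\alpha|$, $\one=(1,\dots,1)$, and $(e_\alpha)$ for the standard basis of $\R^{\cA}$.

Given $\lambda\in\R_+^{\cA}$, cut $I=[0,|\lambda|)$ into half-open intervals $I_\alpha$ of lengths $\lambda_\alpha$, in the order of the top row. The map $T_{\pi,\lambda}$ rearranges them in the order of the bottom row. Thus
$$
T_{\pi,\lambda}x=x+(\Omega_\pi\lambda)_\alpha\quad\text{for }x\in I_\alpha,
$$
where the $(\alpha,\beta)$ entry of the antisymmetric matrix $\Omega_\pi$ is $1$ if $\beta$ precedes $\alpha$ in the bottom row only, $-1$ if $\beta$ precedes $\alpha$ in the top row only, and $0$ otherwise. By $\Lambda(\lambda)$ we denote the subgroup of $\R$ generated by the coordinates of $\lambda$.

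\subsection{Singularities}\label{se:sing}
Consider the graph whose vertices are the $2d$ symbols $\alpha^L,\alpha^R$, $\alpha\in\cA$, and whose edges are the following:
\begin{itemize}
\item a \emph{top edge} joining $\alpha^R$ and $\beta^L$ whenever $\beta$ immediately follows $\alpha$ in the top row,
\item a \emph{bottom edge} joining $\alpha^R$ and $\beta^L$ whenever $\beta$ immediately follows $\alpha$ in the bottom row,
\item the \emph{left edge} joining $\alpha^L$ and $\beta^L$, where $\alpha,\beta$ are the first letters of the rows,
\item the \emph{right edge} joining $\alpha^R$ and $\beta^R$, where $\alpha,\beta$ are the last letters of the rows.
\end{itemize}
Each vertex has degree two. The cycles of this graph are the \emph{singularities} of $\pi$. Those containing the left edge and the right edge are the \emph{left} and the \emph{right} singularity; they may coincide. If we disregard these two edges, top and bottom edges alternate along each cycle. A singularity with $k+1$ top edges has \emph{order} $k$, and $\pi$ is \emph{non-degenerate} if all orders are positive.

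The \emph{defect} of a vector $h\in\R^{\cA}$ at a singularity $s$ is
$$
D_s(h)=\sum_{\alpha^R\in s}h_\alpha-\sum_{\alpha^L\in s}h_\alpha .
$$
All defects vanish if and only if $h\in\Omega_\pi\R^{\cA}$, see~\cite{V84,Vi}. Along a singularity which is neither the left nor the right one the symbols $L$ and $R$ alternate. Hence
\begin{equation}\label{eq:one}
D_s(\one)=0\quad\text{unless $s$ is the left or the right singularity.}
\end{equation}

\subsection{Special flows}
To treat transformations and flows together, let $\A$ stand for $\Z$ or $\R$ and let $h\in\A^{\cA}$ have positive coordinates. Denote by $h_\lambda$ the function equal to $h_\alpha$ on $I_\alpha$ and put
$$
X_\lambda=\{(x,t)\in I\times\A\colon 0\leq t<h_\lambda(x)\}\subset\R\times\A .
$$
The \emph{special action} $\cT^{\lambda}=(\cT^\lambda_t)_{t\in\A}$ on $X_\lambda$ adds $t$ to the second coordinate, with $(x,h_\lambda(x))$ identified with $(T_{\pi,\lambda}x,0)$. It preserves the product $m$ of Lebesgue measure on $\R$ and counting or Lebesgue measure on $\A$. For $\A=\Z$ and $h=\one$ this action is $T_{\pi,\lambda}$ itself. All the sets $X_\lambda$ lie in $\R\times\A$, so it makes sense to ask which points are moved by a map $X_\lambda\to X_{\lambda'}$.

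\subsection{Rauzy induction}\label{se:rauzy}
One step of the Rauzy induction compares the lengths of the last letters of the two rows, removes the shorter length from the right end of $I$, and passes to the first return map. If $a$ is the letter with the greater length and $b$ is the other one, then in the row ending with $b$ the letter $b$ is moved to the position immediately after $a$. The permutations which can be reached from $\pi$ form its \emph{Rauzy class}. Together with the possible steps they form a strongly connected graph, the \emph{Rauzy diagram}. We refer to~\cite{Vi} for this and for the facts below.

Suppose that $n$ steps lead from $(\pi,\lambda)$ to $(\pi^{(n)},\lambda^{(n)})$. The path which they follow in the diagram determines a non-negative matrix $A_n\in GL_d(\Z)$ with
\begin{equation}\label{eq:rauzy}
\lambda=A_n\lambda^{(n)},\qquad A_n^t\,\Omega_\pi A_n=\Omega_{\pi^{(n)}} .
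\end{equation}
The vectors whose induction begins with this path form the open cone $A_n\R_+^{\cA}$, the \emph{cone of the path}. For every $\mu\in\R_+^{\cA}$ the first return map of $T_{\pi,A_n\mu}$ to $[0,|\mu|)$ is $T_{\pi^{(n)},\mu}$. The sequence of letters visited by a point of $[0,|\mu|)$ before its return depends only on its letter for $T_{\pi^{(n)},\mu}$, and not on $\mu$. Moreover, $\cT^{A_n\mu}$ is the special action over $T_{\pi^{(n)},\mu}$ with the vector of heights $A_n^th$.

\section{Tools}
Call $\lambda\in\R_+^{\cA}$ \emph{transitive} if its coordinates are rationally independent and every finite path of the Rauzy diagram occurs in the path of $(\pi,\lambda)$. The first proposition collects Keane's theorem and standard consequences of the ergodicity of the Rauzy induction.

\begin{pr}[\cite{Ke,Ma,V82}, see also~\cite{Vi}]\label{pr:veech}
\leavevmode
\begin{itemize}
\item[(i)] If the coordinates of $\lambda$ are rationally independent, then the induction never stops and $T=T_{\pi,\lambda}$ is minimal. The forward orbits of the $d-1$ interior endpoints of the intervals $TI_\alpha$ are pairwise disjoint and contain no endpoint of any $I_\alpha$.
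\item[(ii)] Almost every $\lambda$ is transitive, and for transitive $\lambda$ the map $T_{\pi,\lambda}$ is uniquely ergodic.
\item[(iii)] Each vertex of the diagram is the end of a path whose matrix has positive entries. Each non-empty open cone in $\R_+^{\cA}$ contains the cone of some path starting at that vertex.
\end{itemize}
\end{pr}

\begin{uw}\label{uw:visit}
For each $\pi^*$ in the Rauzy class of $\pi$ there is $C>0$ with the following property. If $\lambda$ is transitive and $V\subset\R_+^{\cA}$ is a non-empty open cone, then for some $n$
$$
\pi^{(n)}=\pi^*,\qquad \lambda^{(n)}\in V,\qquad \max_\alpha(A_n^th)_\alpha\leq C\min_\alpha(A_n^th)_\alpha\ \text{ for all }h\in\R_+^{\cA}.
$$
Indeed, concatenate at $\pi^*$ the two paths from (iii), and take for $C$ the ratio of the largest to the smallest entry of the matrix of the first path.
\end{uw}

The next fact goes back to Veech~\cite{V84}. We include the verification because we need to follow the left singularity.

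\begin{lm}\label{lm:defect}
There is a bijection $s\mapsto s'$ from the singularities of $\pi$ to those of $\pi^{(n)}$ which sends the left singularity to the left singularity and satisfies $D_{s'}(A_n^th)=D_s(h)$ for all $h\in\R^{\cA}$.
\end{lm}
\begin{proof}
It is enough to consider one step, with $a,b$ as in Section~\ref{se:rauzy}. The vector $A_1^th$ arises from $h$ by adding $h_a$ to $h_b$. If $b$ immediately follows $a$ in the row which ends with $b$, the graph does not change. In this case $b^R,a^R,b^L$ lie on one cycle, so the defects do not change either.

Otherwise let $x$ be the successor of $a$ and $y$ the predecessor of $b$ in that row. In the graph, the path $b^R,a^R,x^L$ is replaced by an edge from $b^R$ to $x^L$, and the edge from $y^R$ to $b^L$ is replaced by the path $y^R,a^R,b^L$. Nothing else changes; in particular the left edge stays in place. So the vertex $a^R$ passes from the cycle of $b^R$ to the cycle of $b^L$, and in both cycles this compensates for the increase of $h_b$.
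\end{proof}

A non-degenerate permutation whose singularities have orders $k_1,\dots,k_r$ determines a connected component of the stratum $\cH(k_1,\dots,k_r)$ of translation surfaces (see Section~\ref{se:flows}). We will use the classification of these components and of Rauzy classes.

\begin{pr}\label{pr:class}
Let $k_1,\dots,k_r$ be positive integers.
\begin{itemize}
\item[(i)] The stratum $\cH(k_1,\dots,k_r)$ is non-empty if and only if $k_1+\dots+k_r$ is even. For $r\geq 3$ it is then connected if some $k_i$ is odd, and otherwise it has two components, distinguished by the parity of the spin structure. If $r\geq2$ and all $k_i$ are even, both parities occur \emph{(Kontsevich and Zorich~\cite{KZ})}.
\item[(ii)] For each component and each $i$ there is a permutation determining this component whose left singularity has order $k_i$. Up to renaming the letters, all such permutations lie in one Rauzy class \emph{(Boissy~\cite{Bo})}.
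\item[(iii)] Suppose that all singularities of $\pi$ have even order. Let $q_\pi$ be the quadratic form on $\F_2^{\cA}$ with $q_\pi(e_\alpha)=1$ for all $\alpha$ and with polar form $\Omega_\pi \bmod 2$. Then $q_\pi$ vanishes on the radical of its polar form, and the parity of the spin structure is its Arf invariant \emph{(see~\cite{Zo})}. Equivalently, the number $\Sigma(\pi)=\sum_{v\in\F_2^{\cA}}(-1)^{q_\pi(v)}$ is positive for even parity and negative for odd parity.
\end{itemize}
\end{pr}

\section{Translation flows on surfaces}\label{se:flows}
Let $\pi$ be non-degenerate. Take $\tau\in\R^{\cA}$ whose sums over non-empty proper initial segments are positive for the top row and negative for the bottom row, and put $h=-\Omega_\pi\tau\in\R_+^{\cA}$. For every $\lambda\in\R_+^{\cA}$ the zippered rectangle construction~\cite{V82,Vi} gives a translation surface $M(\pi,\lambda,\tau)$ of area $\langle h,\lambda\rangle$. Its zeros correspond to the singularities of $\pi$ and have the same orders. Its vertical flow is the special flow $\cT^\lambda$ with heights $h$.

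The numbers $\lambda_\alpha+i\tau_\alpha$ are the periods of a basis of the homology relative to the zeros. So $\Lambda(\lambda)$ is the group of real parts of relative periods. The coordinates of $\Omega_\pi(\lambda+i\tau)$ are the periods of a generating set of the absolute homology. Almost every surface of a stratum is of the form $M(\pi,\lambda,\tau)$, and in these coordinates the Masur--Veech measure class is the Lebesgue class.

\section{Results}

\subsection{The construction - the main proposition}
We begin with the combinatorial pattern on which the construction rests.

\begin{df}\label{df:insert}
Let $j\geq1$. A permutation \emph{has $j$ inserts} if its top and bottom rows contain, as strings of consecutive letters, the words
\begin{equation}\label{eq:string}
c_0\,U_1\,c_1\,U_2\dots U_j\,c_j\qquad\text{and}\qquad c_0\,U_1'\,c_1\,U_2'\dots U_j'\,c_j
\end{equation}
respectively, where the $c_i$ are letters, the $U_i$ are non-empty words, and $U_i'$ is a rearrangement of $U_i$.
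\end{df}

\begin{pr}\label{pr:main}
For each permutation $\pi$ there is a set $G\subset\R_+^{\cA}$ of full measure, invariant under scaling and consisting of transitive vectors, with the following property. Let $\A\in\{\Z,\R\}$, let $h\in\A^{\cA}$ be positive, and assume that for some $j\geq1$:
\begin{itemize}
\item[(i)] the Rauzy class of $\pi$ contains a permutation with $j$ inserts,
\item[(ii)] apart from the left singularity, fewer than $j$ singularities $s$ of $\pi$ have $D_s(h)\neq0$.
\end{itemize}
Then for all $\lambda\in G$ and $\vep>0$ there is a Cantor set $K\subset G$ containing $\lambda$ such that every $\lambda'\in K$ satisfies
\begin{equation}\label{eq:slice}
|\lambda'-\lambda|\leq\vep,\qquad \Omega_\pi\lambda'=\Omega_\pi\lambda,\qquad \langle h,\lambda'\rangle=\langle h,\lambda\rangle,
\end{equation}
and $\cT^{\lambda}$ is isomorphic to $\cT^{\lambda'}$ by a map which moves a set of measure at most $\vep$.
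\end{pr}

\begin{proof}[Outline of the proof]
An insert can be slid by the translation length of the letters surrounding it without changing the conjugacy class (Lemma~\ref{lm:slide}). This conjugacy passes to special actions when the two surrounding letters have equal heights, and by (ii) some insert always has this property (Lemma~\ref{lm:equal}). We slide at a step of the induction at which the letters $c_i$ carry almost all of the length. This gives a new vector in $G$ and an isomorphism with small support (Lemma~\ref{lm:move}). Finally, we repeat this move along a binary tree and pass to the limit along each branch.
\end{proof}

\subsection{The construction - technical details}

\subsubsection{Sliding an insert}
Let $\pi^*$ be a permutation with inserts, and let $c\,U\,c'$ and $c\,U'\,c'$ be one of them together with its surrounding letters. The rows of $\Omega_{\pi^*}$ indexed by $c$ and $c'$ are equal, and they vanish at every letter occurring in~\eqref{eq:string}. By antisymmetry,
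\begin{equation}\label{eq:kernel}
\Omega_{\pi^*}(e_c-e_{c'})=0 .
\end{equation}
For $\mu\in\R_+^{\cA}$ put
\begin{equation}\label{eq:slide}
\delta=(\Omega_{\pi^*}\mu)_c,\qquad \mu'=\mu+\delta\,(e_c-e_{c'}).
\end{equation}
By~\eqref{eq:kernel} the linear map $\mu\mapsto\mu'$ is unipotent, so it belongs to $GL_d(\Z)$.

\begin{lm}\label{lm:slide}
Assume that $|\delta|<\min(\mu_c,\mu_{c'})$. Consider $R=T_{\pi^*,\mu}$ and $R'=T_{\pi^*,\mu'}$, both acting on $J=[0,|\mu|)$. There is an interval $E\subset J$ of length $|\delta|+\sum_{\alpha\in U}\mu_\alpha$ such that:
\begin{itemize}
\item[(a)] each point of $J\setminus E$ has the same letter for $R$ and for $R'$,
\item[(b)] $\psi R=R'\psi$ for some interval exchange $\psi$ of $J$ which is the identity outside $E$,
\item[(c)] for each $g\in\A^{\cA}$ with $g_c=g_{c'}$ there is a step function $u\colon J\to\A$, vanishing outside $E$, with
$$
g_\mu-g_{\mu'}\circ\psi=u\circ R-u .
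$$
\end{itemize}
\end{lm}
\begin{proof}
Let $B$ be the union of the intervals of $R$ labelled by the letters of $cUc'$, and let $Y\subset B$ be the union of those labelled by the letters of $U$. For $R'$ the corresponding unions are $B$ and $Y+\delta\subset B$. Let $E$ be the smallest interval containing $Y$ and $Y+\delta$. Then (a) is clear.

Let $R_0$ be the interval exchange which agrees with $R$ and $R'$ outside $B$ and translates the whole of $B$ by $\delta$. Let $\sigma$ be the identity outside $Y$, and let it rearrange the subintervals of $Y$ from the order $U$ to the order $U'$. Define $\sigma'$ in the same way on $Y+\delta$. Then $R=R_0\sigma$ and $R'=R_0\sigma'$. Since $R_0$ translates $Y$ by $\delta$, we have $\sigma'=R_0\sigma R_0^{-1}$. Therefore
$$
R=\sigma'R_0,\qquad R'=R_0\sigma',
$$
and $\psi=(\sigma')^{-1}$ satisfies $\psi R=R_0=R'\psi$. This proves (b).

For (c), let $f$ be the function equal to $g_c$ on $B$ and to $g_\mu$ elsewhere, and put $v=g_\mu-f$. As $g_c=g_{c'}$, the function $v$ vanishes outside $Y$, and $g_{\mu'}=f+v\circ R_0^{-1}$. The map $\psi$ preserves $B$ and is the identity outside it, so $f\circ\psi=f$. Hence
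$$
g_{\mu'}\circ\psi=f+v\circ R_0^{-1}\circ(\sigma')^{-1}=f+v\circ R^{-1}.
$$
Thus we can take $u=v\circ R^{-1}$, which vanishes outside $RY=Y+\delta$.
\end{proof}

\subsubsection{Isomorphisms with small support}
From now until the end of the proof of Proposition~\ref{pr:main} we assume its conditions (i) and (ii). We fix a permutation $\pi^*$ with $j$ inserts in the Rauzy class of $\pi$.

\begin{lm}\label{lm:equal}
If $\pi^{(n)}=\pi^*$ and $g=A_n^th$, then $g_{c_{i-1}}=g_{c_i}$ for some $1\leq i\leq j$.
\end{lm}
\begin{proof}
In the graph of $\pi^*$ consider the pairwise disjoint sets
\begin{equation}\label{eq:W}
W_i=\{c_{i-1}^R,c_i^L\}\cup\{\alpha^L,\alpha^R\colon\alpha\in U_i\},\qquad 1\leq i\leq j.
\end{equation}
Each vertex of $W_i$ lies on one top edge and one bottom edge, and both stay in $W_i$. So $W_i$ is a union of singularities, none of which is the left one. The sum of the defects of $g$ at these singularities is $g_{c_{i-1}}-g_{c_i}$. By condition (ii) and Lemma~\ref{lm:defect}, there is an $i$ for which all these defects are zero.
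\end{proof}

We now define
$$
G=\{\lambda\in\R_+^{\cA}\colon\text{every positive vector in }GL_d(\Z)\lambda\text{ is transitive}\}.
$$
This set is invariant under scaling. It has full measure by Proposition~\ref{pr:veech}(ii), because $GL_d(\Z)$ is countable. Along with $\lambda$ it contains every positive vector in $GL_d(\Z)\lambda$.

Moreover, $G$ is a $G_\delta$ set. Indeed, rational independence is a $G_\delta$ condition and the occurrence of a given finite path is an open one, so the transitive vectors form a $G_\delta$ set $G_0$. The set $G$ is the intersection, over $N\in GL_d(\Z)$, of the sets $\{\lambda\in\R_+^{\cA}\colon N\lambda\notin\R_+^{\cA}\text{ or }N\lambda\in G_0\}$, and each of them is the union of a relatively closed set and a $G_\delta$ set.

\begin{lm}\label{lm:move}
For all $\lambda\in G$ and $\vep>0$ there exist $\lambda'\in G\setminus\{\lambda\}$ satisfying~\eqref{eq:slice} and an $m$-preserving Borel bijection $\Psi\colon X_\lambda\to X_{\lambda'}$ which conjugates $\cT^\lambda$ to $\cT^{\lambda'}$ and moves a set of measure at most $\vep$.
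\end{lm}
\begin{proof}
Let $0<\eta<1/(j+2)$ and consider the non-empty open cone
$$
V=\Big\{\mu\in\R_+^{\cA}\colon \mu_{c_i}>\frac{|\mu|}{j+2}\text{ for }0\leq i\leq j,\quad \sum_{\alpha\notin\{c_0,\dots,c_j\}}\mu_\alpha<\eta|\mu|\Big\}.
$$
Take $n$ from Remark~\ref{uw:visit} and put $A=A_n$, $\mu=\lambda^{(n)}\in V$, $g=A^th$. By Lemma~\ref{lm:equal} there is an insert $cUc'$ with $g_c=g_{c'}$. Define $\delta$ and $\mu'$ by~\eqref{eq:slide}. The number $\delta$ is a signed sum of lengths of letters which do not occur in~\eqref{eq:string}, so
$$
|\delta|<\eta|\mu|<\min(\mu_c,\mu_{c'}).
$$
Also $\delta\neq0$, since otherwise $T_{\pi,\lambda}$ would have periodic points.

Put $\lambda'=A\mu'$. This is a positive vector in $GL_d(\Z)\lambda$, so $\lambda'\in G$, and
$$
\lambda'-\lambda=\delta A(e_c-e_{c'})\neq 0 .
$$
From~\eqref{eq:rauzy} and~\eqref{eq:kernel} we get $\Omega_\pi\lambda'=\Omega_\pi\lambda$. Next, $\langle h,\lambda'-\lambda\rangle=\delta(g_c-g_{c'})=0$. Since $\mu_c|Ae_c|+\mu_{c'}|Ae_{c'}|\leq|\lambda|$, we also have
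\begin{equation}\label{eq:close}
|\lambda'-\lambda|\leq(j+2)\eta|\lambda| .
\end{equation}

Let $R,R',J,E,\psi,u$ be as in Lemma~\ref{lm:slide}. By Section~\ref{se:rauzy}, $\cT^\lambda$ and $\cT^{\lambda'}$ are the special actions over $R$ and $R'$ under the functions $g_\mu$ and $g_{\mu'}$. Define
$$
\Psi\big(\cT^\lambda_t(x,0)\big)=\cT^{\lambda'}_{t+u(x)}(\psi x,0),\qquad x\in J,\ t\in\A .
$$
By (b) and (c), the measure-preserving bijection $(x,t)\mapsto(\psi x,t+u(x))$ of $J\times\A$ conjugates $(x,t)\mapsto(Rx,t-g_\mu(x))$ to $(x,t)\mapsto(R'x,t-g_{\mu'}(x))$. Hence $\Psi$ is a well-defined $m$-preserving bijection conjugating the two actions.

Let $x\in J\setminus E$. Then $\psi x=x$ and $u(x)=0$. By (a), the point $x$ visits the same sequence of letters under $T_{\pi,\lambda}$ and under $T_{\pi,\lambda'}$ until it returns to $J$. Because $\Omega_\pi\lambda'=\Omega_\pi\lambda$, the two maps translate each letter by the same amount, so these two pieces of orbits consist of the same points. Thus $\Psi$ fixes $\cT^\lambda_t(x,0)$ for $0\leq t<g_\mu(x)$. The set moved by $\Psi$ therefore has measure at most
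\begin{equation}\label{eq:support}
|E|\max_\alpha g_\alpha\leq 2\eta|\mu|\cdot C\min_\alpha g_\alpha\leq 2C\eta\langle g,\mu\rangle=2C\eta\langle h,\lambda\rangle .
\end{equation}
The constant $C$ does not depend on $\eta$, so for small $\eta$ both~\eqref{eq:close} and~\eqref{eq:support} are at most $\vep$.
\end{proof}

\subsubsection{Proof of the main proposition}
\begin{proof}[Proof of Proposition~\ref{pr:main}]
Write $G=\bigcap_{k\geq0}O_k$ with $O_k\subset\R_+^{\cA}$ open. To each binary word $w$ of length $k$ we assign a vector $\lambda_w\in G$, a closed ball $Q_w\subset O_k$ centred at $\lambda_w$ of positive radius at most $2^{-k}\vep$, and an $m$-preserving bijection $\Phi_w\colon X_\lambda\to X_{\lambda_w}$ conjugating the actions.

For the empty word we take $\lambda$, a small ball around it, and the identity. Given the data for $w$, apply Lemma~\ref{lm:move} to $\lambda_w$. It provides a vector $\lambda_{w1}\neq\lambda_w$ in the interior of $Q_w$ and a conjugacy $\Psi_w\colon X_{\lambda_w}\to X_{\lambda_{w1}}$ moving a set of measure at most $2^{-k-1}\vep$. Put
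$$
\lambda_{w0}=\lambda_w,\qquad \Phi_{w0}=\Phi_w,\qquad \Phi_{w1}=\Psi_w\Phi_w,
$$
and choose $Q_{w0}$ and $Q_{w1}$ disjoint and contained in $Q_w$.

The set $K=\bigcap_k\bigcup_{|w|=k}Q_w$ is a Cantor set, and $\lambda\in K\subset G$. Each $\lambda'\in K$ is the limit of the vectors $\lambda_w$ along one infinite branch, so it satisfies~\eqref{eq:slice}. Denote the vectors and the maps along this branch by $\lambda_k$ and $\Phi_k$. By construction,
$$
m\{z\in X_\lambda\colon\Phi_{k+1}z\neq\Phi_kz\}\leq2^{-k-1}\vep .
$$
By the Borel--Cantelli lemma, on a Borel set of full measure the sequence $\Phi_kz$ is eventually constant. Call its final value $\Phi z$. The map $\Phi$ moves a set of measure at most $\vep$. It is injective, since on any two points it agrees with some $\Phi_k$. The image of $m|_{X_\lambda}$ under $\Phi$ is the limit in total variation of the measures $m|_{X_{\lambda_k}}$, and this limit is $m|_{X_{\lambda'}}$. So $\Phi$ is an isomorphism of the measure spaces $X_\lambda$ and $X_{\lambda'}$.

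It remains to check equivariance. Fix $t\in\A$. Suppose that the $T_{\pi,\lambda'}$-orbit of the first coordinate of $z'\in X_{\lambda'}$ contains no endpoint of the exchanged intervals; this is true for almost every $z'$. The endpoints for $\lambda_k$ converge to those for $\lambda'$, while the translation lengths are the same. Hence $\cT^{\lambda_k}_tz'=\cT^{\lambda'}_tz'$ for all large $k$. Consequently, for almost every $z$ and all large $k$,
$$
\Phi\cT^\lambda_tz=\Phi_k\cT^\lambda_tz=\cT^{\lambda_k}_t\Phi_kz=\cT^{\lambda_k}_t\Phi z=\cT^{\lambda'}_t\Phi z .
$$
Thus $\Phi$ is an isomorphism of $\cT^\lambda$ and $\cT^{\lambda'}$.
\end{proof}

\subsection{Application}
We can now state the two main results.

\begin{tw}\label{tw:iet}
Let $\pi$ be a non-degenerate permutation which satisfies one of the following conditions:
\begin{itemize}
\item[(i)] $\pi$ has at least five singularities,
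\item[(ii)] $\pi$ has at least three singularities, and its left and right singularities coincide.
\end{itemize}
Then for almost every $\lambda$, every neighbourhood of $\lambda$ contains a set $K'\ni\lambda$ of cardinality continuum such that the maps $T_{\pi,\lambda'}$, $\lambda'\in K'$, act on the same interval and are minimal, uniquely ergodic and isomorphic to $T_{\pi,\lambda}$. For distinct $\lambda',\lambda''\in K'$ there is no obvious isomorphism of $T_{\pi,\lambda'}$ with $T_{\pi,\lambda''}$ or with $T_{\pi,\lambda''}^{-1}$.
\end{tw}

\begin{tw}\label{tw:flow}
Let $\cH$ be a stratum of translation surfaces with at least three zeros. For almost every $M\in\cH$, every neighbourhood of $M$ in $\cH$ contains continuum many surfaces with the same area and the same absolute periods as $M$, whose vertical flows are uniquely ergodic and isomorphic to the vertical flow of $M$, and whose vertical foliations are pairwise non-homeomorphic.
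\end{tw}

\begin{uw}
Condition (i) of Theorem~\ref{tw:iet} holds for all permutations of the principal stratum in genus $g\geq4$. The assumptions on the singularities serve only to check conditions (i) and (ii) of Proposition~\ref{pr:main}, and these may also hold with fewer singularities. For example,
$$
\begin{pmatrix}1&2&3&4&5&6&7\\7&6&2&4&3&5&1\end{pmatrix}
$$
has the insert $c_0=2$, $U_1=34$, $c_1=5$. It has two singularities of order $2$, one of which is both the left and the right singularity. So the conclusion of Theorem~\ref{tw:iet} holds for it.
\end{uw}

\begin{uw}
We do not treat the remaining permutations with at most four singularities. In particular, the construction gives nothing when there is only one singularity, because $\Omega_\pi$ is then invertible and~\eqref{eq:slice} forces $\lambda'=\lambda$.
\end{uw}

Two things are still needed for the proofs: a supply of inserts, and an invariant of obvious isomorphisms.

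\subsubsection{Rauzy classes containing inserts}
We say that the $i$-th insert \emph{carries} the singularities contained in the set $W_i$ from~\eqref{eq:W}. Their orders depend only on the pair of words $U_i,U_i'$.

\begin{lm}\label{lm:words}
For each even $k\geq2$ there is an insert carrying exactly one singularity, of order $k$. For all odd $k_1,k_2\geq1$ there is an insert carrying exactly two singularities, of orders $k_1$ and $k_2$.
\end{lm}
\begin{proof}
Let $c,c'$ be the surrounding letters, and let a bar denote the reversal of a word. In the first case take $U=u_1\dots u_k$ and $U'=\overline{U}$. As $k$ is even, all vertices lie on the cycle
\begin{equation}\label{eq:cycle}
c^R,\ u_1^L,\ u_2^R,\ u_3^L,\dots,u_k^R,\ (c')^L,\ u_1^R,\ u_2^L,\dots,u_k^L,
\end{equation}
which has $k+1$ top edges.

In the second case take
$$
U=x\,V_1\,y\,V_2\,z,\qquad U'=z\,\overline{V_1}\,y\,\overline{V_2}\,x,
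$$
where $x,y,z$ are letters and $V_i$ is a word of even length $k_i-1$. If $V_1$ and $V_2$ are empty, the cycles are
$$
(c')^L,\ x^R,\ y^L,\ z^R\qquad\text{and}\qquad c^R,\ z^L,\ y^R,\ x^L,
$$
each with two top edges. A non-empty word $V_1=v_1\dots v_l$ replaces the path $x^R,y^L,z^R$ by
$$
x^R,\ v_1^L,\ v_2^R,\dots,v_l^R,\ y^L,\ v_1^R,\ v_2^L,\dots,v_l^L,\ z^R,
$$
just as in~\eqref{eq:cycle}. This adds $l=k_1-1$ top edges to the first cycle. In the same way $V_2$ lengthens the path $z^L,y^R,x^L$ and adds $k_2-1$ top edges to the second cycle.
\end{proof}

\begin{lm}\label{lm:inserts}
If $j\geq1$ and a non-degenerate permutation $\pi$ has at least $2j+1$ singularities, then its Rauzy class contains a permutation with $j$ inserts.
\end{lm}
\begin{proof}
Choose $j$ disjoint pairs of singularities, none of which contains the left one. From each pair select one singularity of even order if there is one, and otherwise select both. By Lemma~\ref{lm:words} there are words $U_i,U_i'$ carrying singularities with the orders selected from the $i$-th pair.

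The singularities which have not been selected include the left one, and the sum of their orders is even. By Proposition~\ref{pr:class} there is a permutation $\pi_0$ with exactly these orders whose left singularity has the same order as that of $\pi$. Pick a letter $c$ of $\pi_0$ and replace it, in the two rows, by the two words~\eqref{eq:string}. Call the result $\pi^*$.

This permutation is irreducible. Indeed, suppose that two non-empty proper initial segments of its rows form the same set. If this set contains all of the new letters or none of them, then $\pi_0$ is reducible. Otherwise the same letters precede $c$ in both rows of $\pi_0$, which again makes $\pi_0$ reducible.

The singularities of $\pi^*$ are those carried by the inserts and those of $\pi_0$, with $c^L,c^R$ renamed $c_0^L,c_j^R$. Hence $\pi^*$ and $\pi$ belong to the same stratum, which has at least three zeros, and their left singularities have the same order. If some order is odd, this stratum is connected and Proposition~\ref{pr:class}(ii) finishes the proof.

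Suppose that all orders are even. Then $\pi_0$ has at least $j+1\geq2$ singularities, so it can be chosen with either parity. Let $F_0$ be the span over $\F_2$ of $e_{c_0}$ and of the $e_\alpha$ with $\alpha$ not occurring in~\eqref{eq:string}. Let $F_1$ be the span of the vectors $e_\alpha+e_{c_0}$, where $\alpha\neq c_0$ occurs in~\eqref{eq:string}. These subspaces are complementary. They are orthogonal for $\Omega_{\pi^*}\bmod 2$, because every new letter is placed like $c_0$ with respect to every old letter, and $c_0$ comes first in both words. On $F_0$ the form $q_{\pi^*}$ is a copy of $q_{\pi_0}$, and on $F_1$ it depends only on the words~\eqref{eq:string}. Therefore
$$
\Sigma(\pi^*)=\kappa\,\Sigma(\pi_0),
$$
where $\kappa$ does not depend on $\pi_0$. By Proposition~\ref{pr:class}(iii) we have $\kappa\neq0$, and the two parities of $\pi_0$ give the two parities of $\pi^*$. We choose $\pi_0$ so that $\pi^*$ has the parity of $\pi$ and apply Proposition~\ref{pr:class}(i) and (ii).
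\end{proof}

\subsubsection{An invariant of obvious isomorphisms}
The next lemma rests on the familiar fact that a conjugacy by a piecewise isometry cannot remove a true discontinuity; compare~\cite{No}.

\begin{lm}\label{lm:obvious}
Let $\pi,\pi'$ be non-degenerate, let $|\lambda|=|\lambda'|$, and assume that each of the vectors $\lambda,\lambda'$ has rationally independent coordinates. If $T=T_{\pi,\lambda}$ and $S=T_{\pi',\lambda'}$ admit an obvious isomorphism, then $\Lambda(\lambda)=\Lambda(\lambda')$.
\end{lm}
\begin{proof}
Let $\Phi T=S\Phi$, where $\Phi$ is almost everywhere an isometry on an interval $L$. By minimality the first entrance time of $T$ into $L$ is a bounded step function, and where it equals $n$ we have $\Phi=S^{-n}\Phi|_LT^n$. So we may assume that $\Phi$ is a piecewise isometry with finitely many pieces. Such maps act on one-sided germs $x+0$ and $x-0$, and $\Phi T=S\Phi$ holds on germs.

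We claim that if $a$ is an interior endpoint of the intervals exchanged by $S$, then for all large $n$ the germs $S^n(a+0)$ and $S^n(a-0)$ are based at different points. The germ $S(a+0)$ is the left end of an image interval. If it is not based at an interior point, it is $0+0$, and by irreducibility its image is based at an interior point. So after one or two steps $a+0$ becomes $p+0$, where $p$ is an interior endpoint of the image intervals. Likewise $a-0$ becomes $p'-0$ for such an endpoint $p'$. In the graph of $\pi'$ the point $a$ corresponds to a top edge, and $p,p'$ correspond to the first bottom edges met when one follows its cycle in the two directions. If $p=p'$, this cycle has only one top edge, contrary to non-degeneracy. So $p\neq p'$, and the claim follows from Proposition~\ref{pr:veech}(i).

Now let $y\in I\setminus\Lambda(\lambda)$. Its $T$-orbit is infinite and stays outside $\Lambda(\lambda)$, so every power of $T$ is a translation near $y$. Put $\xi^\pm=\Phi(y\pm0)$. For large $|n|$ the point $T^ny$ is not a break point of $\Phi$, and then $S^n\xi^+$ and $S^n\xi^-$ are the two germs at one point. As $n$ increases from $-\infty$, this remains true until the common point is an interior endpoint of the intervals of $S$. By the claim that never happens, since the two germs are together again for large $n$. In particular $\xi^+$ and $\xi^-$ lie in the same interval of $S$.

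It follows that the preimage under $\Phi$ of each interval of $S$ is, up to a finite set, a finite union of intervals with endpoints in $\Lambda(\lambda)$. Taking measures we get $\Lambda(\lambda')\subset\Lambda(\lambda)$. The same argument applied to $\Phi^{-1}$ gives the opposite inclusion.
\end{proof}

\subsubsection{Proofs of the main theorems}
We first extract a subset from the Cantor set $K$ of Proposition~\ref{pr:main}. Call $\lambda',\lambda''\in K$ equivalent if $\Lambda(\lambda'')=r\Lambda(\lambda')$ for some $r>0$. In that case $\lambda''=rN\lambda'$ for an integer matrix $N$, and $r$ is determined by $N$ and $\lambda'$ because $\langle h,\cdot\rangle$ is constant on $K$. So the equivalence classes are countable, and there are continuum many of them. Let $K'\subset K$ be a set which contains $\lambda$ and meets each class in one point.

\begin{proof}[Proof of Theorem~\ref{tw:iet}]
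We apply Proposition~\ref{pr:main} with $\A=\Z$ and $h=\one$, taking $j=2$ in case (i) and $j=1$ in case (ii). Its assumptions are satisfied:
\begin{itemize}
\item the Rauzy class of $\pi$ contains a permutation with $j$ inserts by Lemma~\ref{lm:inserts},
\item by~\eqref{eq:one}, apart from the left singularity at most one singularity has a non-zero defect in case (i), and none has in case (ii).
\end{itemize}
For $\lambda'\in K'$ we have $|\lambda'|=|\lambda|$, and $T_{\pi,\lambda'}$ is isomorphic to $T_{\pi,\lambda}$. It is minimal and uniquely ergodic because $\lambda'$ is transitive. The inverse of $T_{\pi,\lambda''}$ has the same length vector, and its permutation is obtained by interchanging the rows, so it is also non-degenerate. Since the groups $\Lambda(\lambda')$, $\lambda'\in K'$, are distinct, Lemma~\ref{lm:obvious} gives the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tw:flow}]
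By Section~\ref{se:flows}, almost every $M\in\cH$ equals $M(\pi,\lambda,\tau)$, where $\pi$ is non-degenerate with at least three singularities and $\lambda\in G$. All defects of $h=-\Omega_\pi\tau$ vanish. By Lemma~\ref{lm:inserts} we may therefore apply Proposition~\ref{pr:main} with $\A=\R$ and $j=1$. By~\eqref{eq:slice}, the surfaces $M(\pi,\lambda',\tau)$, $\lambda'\in K'$, are as close to $M$ as we wish and have its area and its absolute periods. Their vertical flows are uniquely ergodic and isomorphic to that of $M$.

Suppose that a homeomorphism carries the vertical foliation of $M(\pi,\lambda',\tau)$ to that of $M(\pi,\lambda'',\tau)$, where $\lambda',\lambda''\in K'$. It maps zeros onto zeros, as these are the singular points of the foliations. By unique ergodicity it multiplies the transverse measure by a constant, and it preserves or reverses the transverse orientation globally. So the groups $\Lambda(\lambda')$ and $\Lambda(\lambda'')$ of real parts of relative periods are proportional. By the choice of $K'$ this gives $\lambda'=\lambda''$.
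\end{proof}

\footnotesize
\normalsize
\end{document}
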